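\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\Sig}{\mathbf{\Sigma}}
\newcommand{\Pil}{\mathbf{\Pi}}
\newcommand{\Del}{\mathbf{\Delta}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\WO}{\mathrm{WO}}
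\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Scale}{\operatorname{Scale}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\res}{\mathbin{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Projective Regularity from the Periodicity of Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in $\ZFC$ that if $\Pil^1_k$ has the scale property for
infinitely many $k$, then every projective set is Lebesgue measurable
and has the Baire, perfect set and Ramsey properties. Thus the
conclusion of the second periodicity theorem implies projective
regularity, and the regularity hypotheses in the scale version of the
twelfth Delfino problem are redundant. The scale property for any two of
the classes $\Pil^1_k$, $k\geq3$, already implies that every real has a
sharp.
\end{abstract}

\section{Introduction}

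Projective determinacy has two kinds of classical consequences. It gives
each projective set the regularity properties, and it gives the
projective pointclasses a periodic pattern of structural properties:
separation, reduction, uniformization and, strongest of all, the scale
property.

\begin{definition}
Let $\Gamma$ be a boldface projective pointclass and $A\in\Gamma$.
\begin{enumerate}[label=(\arabic*)]
\item A \emph{$\Gamma$-norm} on $A$ is a map
$\psi\colon A\to\mathrm{Ord}$, extended by the value $\infty$ outside
$A$, for which the following two relations belong to $\Gamma$:
\[
x\leq^*y\iff x\in A\wedge\psi(x)\leq\psi(y),\qquad
x<^*y\iff\psi(x)<\psi(y).
\]
\item A \emph{$\Gamma$-scale} on $A$ is a sequence $(\psi_n:n<\omega)$
of $\Gamma$-norms with the following property. If points $x_i\in A$
converge to $x$ and each sequence $(\psi_n(x_i):i<\omega)$ is eventually
constant with value $\lambda_n$, then $x\in A$ and
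$\psi_n(x)\leq\lambda_n$ for all $n$.
\item $\Scale(\Gamma)$, the \emph{scale property}, says that every set
in $\Gamma$ has a $\Gamma$-scale.
\end{enumerate}
\end{definition}

By Moschovakis' second periodicity theorem, $\PD$ implies
$\Scale(\Pil^1_{2n+1})$ and $\Scale(\Sig^1_{2n+2})$ for all $n$. In $L$,
where regularity fails badly, $\Scale(\Sig^1_n)$ holds for all $n\geq2$.
See \cite[5A, 6C]{Moschovakis}.

The twelfth Victoria Delfino problem, due to Woodin, asked whether $\PD$
can be recovered from its consequences. Its hypothesis is that all
projective sets are Lebesgue measurable and have the Baire property, and
that all projective relations have projective uniformizations. Woodin
\cite{Woodin} derived sharps and more from this hypothesis, but Steel
showed that it does not imply $\PD$; see \cite{Delfino,HauserSchindler}.
To our knowledge the problem is open if uniformization or the scale
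property is required at exactly the levels given by $\PD$. Throughout
this work, regularity is assumed in addition to the structural
hypothesis.

The structural properties alone have so far turned out to be weak.
Hoffelner forced over $L$ that $\Sig^1_3$-separation holds together with
a $\Delta^1_3$ well-order of the reals \cite{HoSepWO}, and that
$\Pil^1_3$-uniformization holds \cite{HoPiUnif}. More recently he forced
$\Sig^1_n$-separation for all $n\geq3$ at once, and
$\Pil^1_n$-uniformization for any given $n\geq3$ \cite{HoGlobal}.

We show that the scale property behaves differently. It produces the
regularity properties by itself.

\begin{theorem}\label{thm:main}
Suppose that $\Scale(\Pil^1_k)$ holds for infinitely many $k$. Then every
projective set
\begin{enumerate}[label=(\arabic*)]
\item has the perfect set property,
\item has the Baire property,
\item is Lebesgue measurable, and
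\item has the Ramsey property.
\end{enumerate}
\end{theorem}

Finitely many levels do not suffice. The canonical model $M_{2n}$ with
$2n$ Woodin cardinals satisfies $\Scale(\Pil^1_k)$ for all odd
$k\leq2n+1$ and has a projective well-order of its reals
\cite{SteelPWO}. There is, however, a local version.

\begin{theorem}\label{thm:local}
Let $3\leq k<m$, and suppose $\Scale(\Pil^1_k)$ and $\Scale(\Pil^1_m)$.
Then every $\Sig^1_k$ set has the perfect set property and the Baire
property, and every real has a sharp.
\end{theorem}

So in a forcing extension of $L$ at most one class $\Pil^1_k$, $k\geq3$,
has the scale property. Together with a theorem of Steel we obtain the
following.

\begin{corollary}\label{cor:main}
If $\Scale(\Pil^1_{2n+1})$ holds for all $n$, then the hypothesis of the
twelfth Delfino problem holds, and so does $\Del^1_2$-determinacy.
\end{corollary}

The scale version of the twelfth Delfino problem is therefore the same
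as the question whether the second periodicity theorem has a converse.
We do not settle that question.

The main step is Theorem~\ref{thm:nocodes}: under $\Scale(\Pil^1_k)$, no
$\Del^1_k$ function chooses a real code for each countable ordinal. Given
such a function, we show by induction on $j<k$ that every $\Pil^1_j$ set
is the union of a definably well-ordered family of closed sets. This
provides canonical witnesses for all $\Sig^1_k$ statements, which is
incompatible with the existence of $\Pil^1_k$-norms. The proof uses only
these norms and $\Del^1_k$-scales on $\Pil^1_{k-1}$ sets. The norms
cannot be replaced by separation. In the model of \cite{HoSepWO},
$\Sig^1_3$-separation holds and the well-order gives each $\Del^1_3$ set
a $\Del^1_3$-scale, but every countable ordinal has a least
constructible code.

Several earlier ideas enter the proof. Lemma~\ref{lem:search} develops
the idea of \cite[Theorem~2.1]{HoPiSide}, which says that a $\Del^1_k$
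well-order of the reals excludes $\Pil^1_k$-reduction.
Lemma~\ref{lem:norm} is Solovay's theorem on invariant norms
\cite[34.6]{Kechris} at a higher level. Our dichotomies for trees are
definable versions of arguments of Mansfield \cite{Mansfield}, of Solecki
\cite{Solecki}, and of Goldstern, Repick\'y, Shelah and Spinas
\cite{GRSS}, and of the unfolded Banach--Mazur game. The coding in
Lemma~\ref{lem:coding} is in the style of Groszek and Slaman \cite{GS}
and of Veli\v{c}kovi\'c and Woodin \cite{VW}. The use of models closed
under forcing terms in Section~\ref{sec:verification} follows
\cite{Woodin}.

\subsection*{Organization}

Section~\ref{sec:facts} lists the results which we quote.
Section~\ref{sec:spaces} extends the basic theory of norms to spaces of
ordinals, and Section~\ref{sec:search} treats searches through
well-ordered families of reals. Section~\ref{sec:codes} contains the
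main step. The results stated above are derived in
Section~\ref{sec:verification}, and Section~\ref{sec:questions} records
what remains open.

\subsection*{Notation}

We work in $\ZFC$ and put $\R:=\omega^\omega$. Subsets of
$\omega^{<\omega}$, functions on $\omega^{<\omega}$ and countable
sequences of reals are treated as reals. $\WO$ is the set of reals $w$
which code a well-order $<_w$ of a subset of $\omega$, and $|w|$ is its
order type. $\HC$ is the set of hereditarily countable sets. A set of
reals is \emph{bounded} if one real eventually dominates all its members.
$N_t$ is the set of reals extending $t\in\omega^{<\omega}$. For a subset
$X$ of a product, $X_y$ is its section at $y$ and $\pr X$ is its
projection to the first factor. For a tree $T$ on
$\omega^d\times\Lambda$, $[T]$ is its set of branches and
$p[T]\subseteq\R^d$ is the projection of $[T]$.

\section{Scales, category and sharps}\label{sec:facts}

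\begin{fact}[{\cite[4E, 7A]{Moschovakis}}]\label{fact:basic}
Let $k\geq1$.
\begin{enumerate}[label=(\alph*)]
\item $\Scale(\Pil^1_k)$ implies uniformization for $\Pil^1_k$ and for
$\Sig^1_{k+1}$.
\item (Recursion theorem.) There is a $\Pil^1_k$ set $U\subseteq\R^2$
such that for every $\Pil^1_k$ set $P\subseteq\R^2$ there is $e\in\R$
with $U_e=P_e$.
\end{enumerate}
\end{fact}

A node of a tree on $\omega$ is \emph{splitting} if it has infinitely
many immediate successors. A nonempty tree is \emph{superperfect} if
every node has a splitting extension.

\begin{fact}\label{fact:category}
\begin{enumerate}[label=(\alph*)]
\item (Kechris, Saint Raymond; see \cite[21.F]{Kechris}.) Every unbounded
analytic set contains $[P]$ for some superperfect tree $P$.
\item (\cite[8.49]{Kechris}.) If a prewellorder of a nonmeager set has
the Baire property in the plane, then one of its classes is nonmeager.
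\end{enumerate}
\end{fact}

\begin{fact}[Woodin \cite{Woodin}]\label{fact:woodin}
If $a$ is a real and $a^\#$ does not exist, then some set-generic
extension contains a real $y$ with $\R\subseteq L[y]$.
\end{fact}

\begin{proof}
Let $\mu$ be a singular cardinal. By Jensen's covering lemma,
$\mu^+=(\mu^+)^{L[a]}$. Collapse $\mu$ to $\omega$, and then force the
continuum hypothesis without adding reals. Now $\omega_1=\omega_1^{L[b]}$
for a real $b$, and $\HC\subseteq L[B]$ for some $B\subseteq\omega_1$.
Code $B$ by a real $r$, using an almost disjoint family from $L[b]$. This
forcing is ccc and contained in $\HC$, so every real of the extension has
a name in $L[B]$. Hence $y=b\oplus r$ is as required.
\end{proof}

The last fact is used only for Corollary~\ref{cor:main}. We state it
relativized to a real $a$.

\begin{fact}[Steel {\cite[\S7]{SteelCMIP}}]\label{fact:steel}
Suppose that every real has a sharp and that $\Sigma^1_3(x)$ has the
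separation property for all reals $x\geq_Ta$. Then
$\Del^1_2$-determinacy holds.
\end{fact}

\section{Norms on quotient spaces}\label{sec:spaces}

From here to the end of Section~\ref{sec:codes} we fix $k\geq3$ and
assume $\Scale(\Pil^1_k)$. We write $\Sig$, $\Pil$, $\Del$ for
$\Sig^1_k$, $\Pil^1_k$, $\Del^1_k$. Real parameters are always allowed.

\subsection{Spaces and index sets}

\begin{definition}
A \emph{space} is a quotient $X/E$, where $X\subseteq\R$ and the
equivalence relation $E$ on $X$ are both $\Del$. A subset of $X/E$ is
$\Sig$, $\Pil$ or $\Del$ if its preimage in $X$ is. An \emph{index set}
is a space together with a $\Del$ well-order.
\end{definition}

Countable sums and products of spaces are spaces. The class $\Sig$ is
closed under countable unions and intersections and under existential
quantification over any space, and dually for $\Pil$. A total function
between spaces is called $\Del$ if its graph is $\Sig$. The graph is then
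$\Del$, and all three classes are closed under substitution of such
functions.

Examples of index sets are $\omega$ and $\omega_1=\WO/{\cong}$. Index
sets are closed under finite products, under countable sums and under
$\Lambda\mapsto\Lambda^{<\omega}$. A $\Del$ prewellorder of a space is
the same thing as a $\Del$ function onto an index set. We call such a
function a \emph{$\Del$-norm}.

\begin{lemma}\label{lem:norm}
Every $\Pil$ subset of a space has a $\Pil$-norm.
\end{lemma}

\begin{proof}
Let $P\subseteq X$ be $\Pil$ and $E$-invariant. We need an $E$-invariant
$\Pil$-norm on $P$. Regard the set $U$ of Fact~\ref{fact:basic}(b) as a
set of reals $\la e,v\ra$, and fix a $\Pil$-norm $\psi$ on it. Choose
$e_0$ with $U_{e_0}=P$ and put $\pi(x):=\la e_0,x\ra$. Let $R(e,v,u)$ be
the $\Sig$ relation which says that one of the following holds:
\begin{itemize}
\item $u=v$;
\item $u=\la e,v'\ra$ for some $v'$ with $\neg(v\leq^*v')$;
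\item $v=\pi(x)$ and $u=\pi(x')$ for some $x\mathrel Ex'$.
\end{itemize}
By the recursion theorem there is $e$ such that, with $b(v):=\la e,v\ra$,
\[
b(v)\in U\iff\forall u\,\bigl(R(e,v,u)\to u<^*b(v)\bigr).
\]
We show by induction on $\psi(v)$ that $v\in U$ implies $b(v)\in U$. By
the induction hypothesis and the invariance of $P$, every $u$ with
$R(e,v,u)$ lies in $U$. If $b(v)\notin U$, the right-hand side above
would hold, a contradiction. It follows that for $v,v'\in U$ and
$x,x'\in P$,
\begin{gather*}
\psi(v)<\psi(b(v)),\qquad
\psi(v')<\psi(v)\Rightarrow\psi(b(v'))<\psi(b(v)),\\
x\mathrel Ex'\Rightarrow\psi(\pi(x'))<\psi(b(\pi(x))).
\end{gather*}
Put $\chi(x):=\sup_n\psi(b^n(\pi(x)))$ for $x\in P$. By the first two
properties,
\[
x\leq^*_\chi x'\iff\exists n\ \pi(x)<^*b^n(\pi(x')),\qquad
x<^*_\chi x'\iff\forall n\ b^n(\pi(x))\leq^*\pi(x').
\]
So $\chi$ is a $\Pil$-norm, and it is invariant by the third property.
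\end{proof}

For a space $\cX=X/E$, let $U^\cX\subseteq\R\times\cX$ consist of the
pairs $(e,[x])$ such that $(e,x')\in U$ for all $x'\mathrel Ex$. Then
$U^\cX$ is $\Pil$, and for every $\Pil$ set $P\subseteq\R\times\cX$ there
is $e$ with $U^\cX_e=P_e$. By Lemma~\ref{lem:norm}, $U^\cX$ has a
$\Pil$-norm, and from now on $\leq^*$ and $<^*$ refer to such a norm.

A property $\Psi(w,Z)$ of points $w$ and sets $Z\subseteq\cX$ is
\emph{$\Pil$ on $\Sig$} if $\{(w,y):\Psi(w,Z_y)\}$ is $\Pil$ whenever
$\cY$ is a space and $Z\subseteq\cY\times\cX$ is $\Sig$. The same term is
used for properties $\Phi(Z)$. The usual consequences of norms now hold
in all spaces.

\begin{lemma}\label{lem:tools}
Let $\cX$ be a space.
\begin{enumerate}[label=(\alph*)]
\item (Selection.) Every $\Pil$ subset of $\cX\times\omega$ with nonempty
sections contains the graph of a $\Del$ function $\cX\to\omega$.
\item (Reflection.) If $\Phi$ is $\Pil$ on $\Sig$ and holds of a $\Sig$
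set $A\subseteq\cX$, then it holds of some $\Del$ set $D\supseteq A$. In
particular, between a $\Sig$ set and a $\Pil$ superset there is a $\Del$
set.
\item (Induction.) If $\Psi$ is $\Pil$ on $\Sig$, then one of the
following holds.
\begin{enumerate}[label=(\roman*)]
\item There is a nonempty $K\subseteq\cX$ with $\neg\Psi(w,K)$ for all
$w\in K$.
\item There is a $\Del$-norm $\rho$ on $\cX$ with
$\Psi(w,\{w':\rho(w')\geq\rho(w)\})$ for all $w\in\cX$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a $\Pil$-norm on the set. In each section choose the least
number among those of minimal norm. The graph is $\Pil$, and since the
function is total, so is its complement.

(b) Add a new point $*$ to $\cX$ and let $U':=U^{\cX\cup\{*\}}$. Put
$D^e:=\{x\in\cX:\neg((e,x)<^*(e,*))\}$. Choose $e$ such that
$(e,x)\in U'$ iff $x\notin A$, for $x\in\cX$, and $(e,*)\in U'$ iff
$\Phi(D^e)$. If $(e,*)\notin U'$, then $D^e=A$, a contradiction. So
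$\Phi(D^e)$ holds, and $D^e=\{x:(e,*)\leq^*(e,x)\}$ is a $\Del$ superset
of $A$.

(c) Put $Z^{e,w}:=\{w':\neg((e,w')<^*(e,w))\}$ and choose $e$ such that
$w\in U^\cX_e$ iff $\Psi(w,Z^{e,w})$. Let $K:=\cX\setminus U^\cX_e$. For
$w\in K$ we have $Z^{e,w}=K$, so (i) holds if $K\neq\varnothing$.
Otherwise the norm of $(e,w)$ defines $\rho(w)$ as in (ii).
\end{proof}

\subsection{Trees}

\begin{lemma}\label{lem:tree}
Every $\Sig$ set $X\subseteq\R^d$ is $p[T]$ for a $\Sig$ tree $T$ on
$\omega^d\times\Lambda$, where $\Lambda$ is an index set.
\end{lemma}

\begin{proof}
Write $X=\pr B$ with $B\subseteq\R^d\times\R$ in $\Pil^1_{k-1}$, and let
$(\varphi_i)$ be a $\Pil$-scale on $B$. Since $B$ is $\Del$, each
$\varphi_i$ is a $\Del$-norm, onto an index set $\Lambda_i$. Let
$\Lambda$ be the sum of the sets $\omega\times\Lambda_i$. Let $T$ consist
of all pairs $(x\res n,\la(y(i),\varphi_i(x,y)):i<n\ra)$ with
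$(x,y)\in B$ and $n<\omega$.
\end{proof}

We call the finite sequences from $\omega^d\times\Lambda$ \emph{nodes},
whether or not they lie in $T$. They form an index set. For a node $s$
and a set $Z$ of nodes, let $X(s,Z)$ be the projection of the set of
branches of $T$ which pass through $s$ and have all their initial
segments in $Z$.

\begin{lemma}\label{lem:kernel}
Let $X=p[T]$ be as in Lemma~\ref{lem:tree}, and let $\Phi$ be a property
of subsets of $\R^d$ which is $\Pil$ on $\Sig$. One of the following
holds.
\begin{enumerate}[label=(\roman*)]
\item There is a nonempty set $K$ of nodes with $\neg\Phi(X(s,K))$ for
all $s\in K$.
\item $X$ is a union of sets $X^s$, indexed by the nodes, such that
$\Phi(X^s)$ holds for all $s$ and the relation $x\in X^s$ is $\Sig$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tools}(c) to the property $\Phi(X(s,Z))$. In its
second case put $X^s:=X(s,\{s':\rho(s')\geq\rho(s)\})$. Given a branch of
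$T$ over $x$, let $s$ be an initial segment of it with $\rho(s)$ minimal.
Then $x\in X^s$.
\end{proof}

\section{Well-ordered searches}\label{sec:search}

\begin{definition}
A set of reals is \emph{enumerable} (at level $k$) if it is the range of
a $\Del$ function on an index set. A set is an \emph{enumerable union of
closed sets} if it is $\bigcup_{S\in\mathcal S}[S]$ for an enumerable set
$\mathcal S$ of trees on $\omega$. \emph{Enumerable unions of analytic
sets} are defined in the same way, using projections of trees on
$\omega\times\omega$.
\end{definition}

We do not know whether $\Del$ is closed under quantification over index
sets. The next lemma is a substitute. If an enumerable list contains a
solution to a $\Del$ problem, then we can find a solution, though perhaps
not one from the list.

\begin{lemma}\label{lem:search}
Let $\cX$ be a space and $\Lambda$ an index set, and let
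$C\subseteq\cX\times\R$ and $g\colon\cX\times\Lambda\to\R$ be $\Del$.
There is a $\Del$ function $h\colon\cX\to\R$ such that for all $x$,
\[
\exists\xi\ C(x,g(x,\xi))\ \Longrightarrow\ C(x,h(x)).
\]
\end{lemma}

\begin{proof}
Using a Borel isomorphism, replace $\R$ by $2^\omega$. We may assume that
$\Lambda$ has a largest element $\top$ which is not needed as a witness
$\xi$. Let $U':=U^{\cX\times\Lambda\times\omega\times2}$. Given
$e,x,\eta,n$, write $u_i:=(e,x,\eta,n,i)$. Say that $0$ \emph{wins at
$n$} if $u_0\leq^*u_1$, and that $1$ \emph{wins at $n$} if $u_1<^*u_0$.
If $u_0$ or $u_1$ lies in $U'$, then exactly one $i$ wins, and
$u_i\in U'$.

Call $y\in2^\omega$ a \emph{guess at $\eta$} if there is no $n$ at which
$1-y(n)$ wins. Call $y$ an \emph{output at $\eta$} if $C(x,y)$ holds and
either $y$ is a guess at $\eta$, or $y=g(x,\eta)$ and some guess $y'$ at
$\eta$ satisfies $\neg C(x,y')$. Both notions are $\Sig$ in
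$(e,x,\eta,y)$. So we can fix $e$ such that
\[
(e,x,\eta,n,i)\in U'\iff
\text{every output $y$ at any $\xi<\eta$ satisfies $y(n)=i$}.
\]

Fix $x$. We show by induction on $\eta$ that there is exactly one guess
at $\eta$, and that at most one real is an output at a stage $\leq\eta$.
By the induction hypothesis at most one real is an output before $\eta$.
So for every $n$ some $u_i$ lies in $U'$, and the guess at $\eta$ is
unique. It follows that there is at most one output at $\eta$. If $y$ was
an output before $\eta$, then $y$ is the guess at $\eta$, and hence the
output at $\eta$. This completes the induction.

Let $h(x)$ be the guess at $\top$. Then $h$ is total and has a $\Sig$
graph. If $C(x,g(x,\xi))$ holds with $\xi<\top$, then there is an output
at $\xi$, and this output is $h(x)$.
\end{proof}

\begin{corollary}\label{cor:search}
\begin{enumerate}[label=(\alph*)]
\item If, in Lemma~\ref{lem:search}, every nonempty section $C_x$
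contains some $g(x,\xi)$, then $\pr C$ is $\Del$. In particular, $\Del$
is closed under quantification over any set of reals which is both
enumerable and $\Del$.
\item For every $\Del$ function $g\colon\R\times\Lambda\to\R$ there is a
$\Pil^1_{k-1}$ set $W\subseteq\R^2$ such that every section $W_y$ is
nonempty and contains no real of the form $g(y,\xi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $x\in\pr C$ iff $C(x,h(x))$.

(b) Write $(e,y)\notin U\iff\exists z\,B(e,y,z)$ with
$B\in\Pil^1_{k-1}$. By Lemma~\ref{lem:search} there is a $\Del$ function
$h$ such that $\exists\xi\,B(e,y,g(y,\xi))$ implies $B(e,y,h(e,y))$. By
the recursion theorem there is $e$ such that for all $y$,
\[
\exists z\,B(e,y,z)\iff\neg B(e,y,h(e,y)).
\]
Then $B(e,y,h(e,y))$ fails for every $y$, so $W:=B_e$ is as required.
\end{proof}

\section{Codes for countable ordinals}\label{sec:codes}

\begin{theorem}\label{thm:nocodes}
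Let $k\geq3$ and assume $\Scale(\Pil^1_k)$. There is no $\Del^1_k$
function $\alpha\mapsto c_\alpha$ from $\omega_1$ to $\WO$ with
$|c_\alpha|=\alpha$ for all $\alpha$.
\end{theorem}

Throughout this section we assume, toward a contradiction, that there is
such a function. Its range $C$ is enumerable. It is also $\Del$, because
$w\in C$ iff $w\in\WO$ and $w=c_{|w|}$.

\subsection{An unbounded family}

For $S\subseteq\omega^{<\omega}$, let $R(S)$ be the least set
$R\subseteq\omega^{<\omega}$ which contains $t$ whenever
$t\cat m\in S\cup R$ for infinitely many $m$. Each $t\in R(S)$ has a
countable \emph{rank}, the stage at which it enters this induction. For
such a $t$ there are infinitely many $m$ such that $t\cat m$ lies in $S$
or has smaller rank than $t$. The relation $t\in R(S)$ is $\Pi^1_1$ and
monotone in $S$. Since $t\in R(S)$ iff $t\in R(S_0)$ for some
$S_0\subseteq S$, the property $t\notin R(S)$ is $\Pil$ on $\Sig$.

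\begin{lemma}\label{lem:unbounded}
Some enumerable set of reals is unbounded.
\end{lemma}

\begin{proof}
Suppose that all enumerable sets are bounded. Let $X$ be the set of all
$(x,z)\in\R^2$ for which there are no $c\in C$ and $f\leq_Tx\oplus c$
with $z\leq f$ pointwise. By Corollary~\ref{cor:search}(a), $X$ is
$\Del$. For fixed $x$ the functions $f$ in question form an enumerable
set, so $X_x\neq\varnothing$.

Write $X=p[T]$ as in Lemma~\ref{lem:tree}, and denote the first two
coordinates of a node $s$ by $x_s$ and $z_s$. A \emph{position} is a pair
$(s,t)$ of a node $s$ and a sequence $t\in\omega^{<\omega}$. For a set
$Z$ of positions put
\[
S(s,Z):=\{t:\text{some immediate successor $s'\in T$ of $s$ has
$x_{s'}\subseteq t$ and $(s',t)\in Z$}\}.
\]
Apply Lemma~\ref{lem:tools}(c) to the property $t\notin R(S(s,Z))$ of
$(s,t)$ and $Z$.

\medskip
\emph{Case (i): there is $K\neq\varnothing$ with $t\in R(S(s,K))$ for all
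$(s,t)\in K$.} Fix $(s^*,t^*)\in K$. Choose a countable set of nodes
which contains $s^*$ and, with each node $s$, a witness $s'$ for every
$t\in S(s,K)$. We use only these nodes. Choose $c\in C$ such that $|c|$
exceeds all ranks in all the corresponding sets $R(S(s,K))$.

We construct a real $x\supseteq t^*$ and nodes $s^m$ for
$m\geq m_0:=|t^*|$, with $s^{m_0}=s^*$ and $x\res m\in R(S(s^m,K))$. At
time $m$, let $a_m$ be the number whose position in $<_c$ is the rank of
$x\res m$ in $R(S(s^m,K))$. Choose $x(m)$ above $a_m$ and above all
entries of $z_{s^m}$, in such a way that $x\res(m+1)$ lies in $S(s^m,K)$
or has smaller rank than $x\res m$. In the first case we \emph{advance}:
$s^{m+1}$ is a witness for $x\res(m+1)\in S(s^m,K)$. Otherwise
$s^{m+1}:=s^m$, and then $a_{m+1}<_ca_m$.

Let $\ell(m)$ be the least $\ell>m$ for which there is no sequence
$b_m>_cb_{m+1}>_c\dots>_cb_\ell$ with $b_i\leq x(i)$ for all $i$. It
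exists by K\"onig's lemma, and the function $\ell$ is recursive in
$x\oplus c$. We advance at least once in each interval $[m,\ell(m))$. So,
with $m_{n+1}:=\ell(m_n)$, the node $s^{m_n}$ has length at least $n$.
The nodes $s^m$ therefore form a branch of $T$ over some pair $(x,z)$,
and $z(n)\leq x(m_{n+1})$ for all $n$. This contradicts $(x,z)\in X$.

\medskip
\emph{Case (ii): there is a $\Del$-norm $\rho$ on the positions with
$t\notin R(S_{s,\rho(s,t)})$ for all $(s,t)$, where
$S_{s,\gamma}:=S(s,\{w:\rho(w)\geq\gamma\})$.} The relation
$t\in S_{s,\gamma}$ is $\Sig$, and $S_{s,\gamma}$ decreases as $\gamma$
increases. We first enlarge it to a $\Del$ relation with the same
properties.

By reflection there is a $\Del$ relation $Y\supseteq S$ with
$t\notin R(Y_{s,\rho(s,t)})$ for all $(s,t)$. The relation
$Y^\circ_{s,\gamma}:=\bigcap_{\gamma'\leq\gamma}Y_{s,\gamma'}$ is $\Pil$,
contains $S$, and is decreasing in $\gamma$. Choose $\Del$ relations
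$D^n\subseteq Y^\circ$ with $S\subseteq D^0$ and
$\bigcup_{\gamma'\geq\gamma}D^n_{s,\gamma'}\subseteq D^{n+1}_{s,\gamma}$.
Then $S':=\bigcup_nD^n$ is $\Del$, is decreasing in $\gamma$, and
satisfies $S\subseteq S'\subseteq Y$.

Let $\gamma(s,t)$ be the least $\gamma$ with $t\notin R(S'_{s,\gamma})$.
Thus $\gamma(s,t)\leq\rho(s,t)$. Call $m$ \emph{bad} for $(s,t)$ if there
is $\gamma$ with
\[
t\notin R(S'_{s,\gamma})\quad\text{and}\quad
t\cat m\in S'_{s,\gamma}\cup R(S'_{s,\gamma}).
\]
This is a $\Sig$ condition, because $S'$ is $\Del$. If some $\gamma$
witnesses it, then so does $\gamma(s,t)$. Hence only finitely many $m$
are bad for $(s,t)$. By selection there is a $\Del$ function $H$ such
that no $m\geq H(s,t)$ is bad for $(s,t)$.

The functions $H(s,\cdot)$ form an enumerable set. So there is
$b\colon\omega^{<\omega}\to\omega$ such that, for each $s$,
$H(s,t)\leq b(t)$ for all but finitely many $t$. Define $x$ by
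$x(m):=b(x\res m)$. Choose $z\in X_x$ and a branch $(s_n:n<\omega)$ of
$T$ over $(x,z)$. Fix $n$. For all large $m$, the number $x(m)$ is not
bad for $(s_n,x\res m)$. So $x\res(m+1)$ lies neither in
$R(S'_{s_n,\gamma})$ nor in $S_{s_n,\gamma}$, where
$\gamma=\gamma(s_n,x\res m)$. This gives
\begin{align*}
\gamma(s_n,x\res(m+1))&\leq\gamma(s_n,x\res m),\\
\gamma(s_{n+1},x\res(m+1))\leq\rho(s_{n+1},x\res(m+1))
 &<\gamma(s_n,x\res m).
\end{align*}
By the first line, $\gamma(s_n,x\res m)$ is eventually constant in $m$,
say with value $\gamma_n$. By the second line $\gamma_{n+1}<\gamma_n$ for
all $n$, a contradiction.
\end{proof}

\subsection{Coding into superperfect trees}

The next lemma involves no definability.

\begin{lemma}\label{lem:coding}
Let $D\subseteq\R$ be unbounded, $P$ a superperfect tree and
$r\in2^\omega$. There are $x\in[P]$ and $d,d'\in D$ with
$r\leq_Tx\oplus d\oplus d'$.
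\end{lemma}

\begin{proof}
Passing to running maxima, we may assume that all members of $D$ are
nondecreasing. We use the following observation. Given countably many
functions $h_i\colon I_i\to\omega$ with $I_i\subseteq\omega$ infinite,
there is $d\in D$ such that, for each $i$, $d(n)\geq h_i(n)$ for
infinitely many $n\in I_i$. To see this, take a function which eventually
dominates each of the maps $n\mapsto h_i(\min(I_i\setminus n))$, and take
$d\in D$ which it does not eventually dominate.

For each splitting node $t$ and each $n$ with $t\cat n\in P$, fix a
branch through $t\cat n$ with infinitely many splitting nodes. Let
$t[n,\ell]$ be the first splitting node on this branch whose length
exceeds both $|t|$ and $\ell$. Applying the observation twice, choose
first $d\in D$ and then $d'\in D$ such that for every splitting node $t$
the set
\[
J_t:=\{n:t\cat n\in P,\ |t[n,0]|\leq d(n),\
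\text{and all entries of $t[n,d(n)]$ are at most $d'(n)$}\}
\]
is infinite. Note that $t[n,0]\subseteq t[n,d(n)]$.

Let $t_0$ be splitting and $n_0\in J_{t_0}$. Put $t_{i+1}:=t_i[n_i,0]$ if
$r(i)=0$, and $t_{i+1}:=t_i[n_i,d(n_i)]$ if $r(i)=1$. Then choose
$n_{i+1}\in J_{t_{i+1}}$ with $n_{i+1}>d'(n_i)$. Let $x:=\bigcup_it_i$.
The first entry of $x$ which exceeds $d'(n_i)$ is $n_{i+1}$, and it
occurs at position $|t_{i+1}|$. Moreover, $r(i)=0$ iff
$|t_{i+1}|\leq d(n_i)$. So $r$ can be computed from $x$, $d$, $d'$ and
$n_0$.
\end{proof}

\subsection{Unions of closed sets}

\begin{proposition}\label{prop:step}
Let $1\leq j<k$. If every $\Sig^1_j$ set is an enumerable union of
analytic sets, then every $\Pil^1_j$ set is an enumerable union of closed
sets.
\end{proposition}

\begin{proof}
Let $B\subseteq\R$ be $\Pil^1_j$. We may assume $B\neq\R$. The set
$(\R\setminus B)^\omega$ is $\Sig^1_j$, hence an enumerable union of
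analytic sets. Replace each of these by the set of all terms of its
members. This yields an enumerable set $\mathcal A$ of trees on
$\omega\times\omega$ such that $p[A]\cap B=\varnothing$ for all
$A\in\mathcal A$, and
\begin{equation}\label{eq:cofinal}
\text{every countable subset of $\R\setminus B$ is contained in $p[A]$
for some $A\in\mathcal A$.}
\end{equation}

By Lemma~\ref{lem:unbounded}, fix an enumerable unbounded set $D$. The
set $Q:=\mathcal A\times C\times D\times D$ is enumerable. Every real of
$L[y,q]$ has a countable position in the canonical well-order of that
model, and the real at position $\alpha$ is $\Delta^1_2$ uniformly in
$y$, $q$ and a code for $\alpha$. So Corollary~\ref{cor:search}(b) gives
a $\Del$ set $W\subseteq\R^2$ with
\begin{equation}\label{eq:avoid}
W_y\neq\varnothing\quad\text{and}\quad W_y\cap L[y,q]=\varnothing
\qquad\text{for all $y\in\R$ and $q\in Q$.}
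\end{equation}
Let $X:=\{(y,z)\in W:y\in B\}$, so that $\pr X=B$, and write $X=p[T]$.
Apply Lemma~\ref{lem:kernel} to the property
\[
\Phi(Z):\quad\text{the closure of $\pr Z$ is contained in $B$.}
\]
It is $\Pil$ on $\Sig$, since $B$ is $\Del$.

Suppose that case (ii) of that lemma holds, with $X=\bigcup_sX^s$. The
set $S$ of all pairs $(s,t)$ with $N_t\cap\pr X^s\neq\varnothing$ is
$\Sig$. It satisfies
\[
\forall s\,\forall y\ \bigl(\forall n\ (s,y\res n)\in S\ \to\
y\in B\bigr),
\]
and this property of $S$ is $\Pil$ on $\Sig$. By reflection, some $\Del$
set $S'\supseteq S$ has the same property. Then $B$ is the union of the
closed sets $\{y:\forall n\ (s,y\res n)\in S'\}$, as required. It remains
to refute case (i). Let $K$ be as in that case.

\emph{Step 1: A countable subtree.} For $s\in K$ choose a point
$u_s\notin B$ in the closure of $\pr X(s,K)$. Choose also a sequence of
branches of $T$ through $s$, with all initial segments in $K$, whose
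first coordinates converge to $u_s$. Starting from one node of $K$ and
closing under the initial segments of these branches, we obtain a
countable tree $T'\subseteq T\cap K$. Let $\pi\colon[T']\to\R$ give the
first coordinate, and let $[T'_s]$ be the set of branches of $T'$ through
$s$. Then $u_s$ lies in the closure of $\pi([T'_s])$ for every $s\in T'$.
The set $X':=p[T']$ is an analytic subset of $X$. Let $r\in2^\omega$ be
an analytic code for $X'$, and put $Y:=\pr X'\subseteq B$.

By \eqref{eq:cofinal} there is $A\in\mathcal A$ with $u_s\in p[A]$ for
all $s\in T'$. For $y\in Y$ the section tree $A(y)$ is well-founded. By
the boundedness theorem there is $c\in C$ such that $Y$ is contained in
the Borel set $E$ of all $y$ for which $A(y)$ is well-founded with all
ranks below $|c|$. For $y\in E$ define
$F(y)\colon\omega^{<\omega}\to\omega$ as follows. If $t\in A(y)$, then
$F(y)(t)$ is the number whose position in $<_c$ is the rank of $t$ in
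$A(y)$. Otherwise $F(y)(t):=0$. The map $F$ is Borel, and
$F(y)\in L[y,A,c]$.

\emph{Step 2: $F[Y]$ is unbounded.} Otherwise $F[Y]$ is covered by
countably many pointwise bounded sets. By the Baire category theorem in
$[T']$, there are $s\in T'$ and a dense subset of $[T'_s]$ on which
$F\circ\pi$ is pointwise bounded. So there are $y_i\in Y$ converging to
$u_s$ such that the $F(y_i)$ lie in one compact set. We may assume that
they converge to some $f$. If $t\subsetneq t'$ both belong to $A(u_s)$,
then they belong to $A(y_i)$ for all large $i$, and so $f(t')<_cf(t)$.
Thus $A(u_s)$ is well-founded, contrary to $u_s\in p[A]$.

\emph{Step 3: A member of $Y$ which decodes $X'$.} By
Fact~\ref{fact:category}(a), the analytic set $F[Y]$ contains the
branches of a superperfect tree. By Lemma~\ref{lem:coding} there are
$y\in Y$ and $d,d'\in D$ with $r\leq_TF(y)\oplus d\oplus d'$. Hence
$r\in L[y,q]$, where $q:=(A,c,d,d')\in Q$. The section $X'_y$ is nonempty
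and $\Sigma^1_1(r,y)$, so by absoluteness it has a member in $L[y,q]$.
Since $X'_y\subseteq W_y$, this contradicts \eqref{eq:avoid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nocodes}]
The hypothesis of Proposition~\ref{prop:step} is trivial for $j=1$. By
taking projections, its conclusion for $j$ gives its hypothesis for
$j+1$. So every $\Pil^1_{k-1}$ set is an enumerable union of closed sets.
Take a $\Pil^1_{k-1}$ set $B\subseteq\R^2$ such that $\pr B$ is not
$\Del$, and write it as such a union $\bigcup_\xi B^\xi$. Let $g(x,\xi)$
be the leftmost point of the closed set $B^\xi_x$ if this set is
nonempty, and a fixed real otherwise. Then $g$ is $\Del$, and every
nonempty section $B_x$ contains some $g(x,\xi)$. By
Corollary~\ref{cor:search}(a), $\pr B$ is $\Del$, a contradiction.
\end{proof}

\section{Verification of the regularity properties}\label{sec:verification}

\begin{lemma}\label{lem:countable}
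Let $3\leq k<m$, and suppose $\Scale(\Pil^1_k)$ and $\Scale(\Pil^1_m)$.
Then every set of reals which is enumerable at level $k$ is countable.
\end{lemma}

\begin{proof}
Suppose that $g\colon\Lambda\to\R$ is an enumeration at level $k$ with
uncountable range. For $\alpha<\omega_1$ put $y_\alpha:=g(\xi_\alpha)$,
where $\xi_\alpha$ is least with
$g(\xi_\alpha)\notin\{y_\beta:\beta<\alpha\}$. The relation ``$w\in\WO$
and $y=y_{|w|}$'' says that there is a sequence along $w$ which obeys
this recursion, so it is $\Sig^1_{k+1}$. By Fact~\ref{fact:basic}(a)
there is a function $u$ with $\Sig^1_{k+1}$ graph such that
$u(y_\alpha)\in\WO$ and $|u(y_\alpha)|=\alpha$ for all $\alpha$. The map
$\alpha\mapsto u(y_\alpha)$ is total and has a $\Sig^1_m$ graph. This
contradicts Theorem~\ref{thm:nocodes} at level $m$.
\end{proof}

In the next two subsections we fix $k\geq3$, keep the notation $\Sig$,
$\Pil$, $\Del$, and assume:
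\begin{equation}\label{eq:standing}
\text{$\Scale(\Pil^1_k)$ holds, and every enumerable set of reals is
countable.}
\end{equation}

\subsection{Perfect sets and category}

\begin{proposition}\label{prop:psp}
Every $\Sig$ set is countable or has a perfect subset.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:kernel} to $X=p[T]$ and the property of having at
most one element. In case (i), every node of $K$ has two extensions in
$K\cap T$ with incompatible first coordinates, so $X$ has a perfect
subset. In case (ii), the $\Sig$ sets
\[
\{(s,n,i):\exists x\in X^s\ x(n)=i\}\quad\text{and}\quad
\{(s,n,i):\exists x\in X^s\ x(n)\neq i\}
\]
are disjoint. Let $D$ be a $\Del$ set which contains the first and misses
the second. If $X^s=\{x\}$, then $D_s$ is the graph of $x$. The sets
$D_s$ form an enumerable family, so $X$ is countable.
\end{proof}

\begin{proposition}\label{prop:baire}
Every $\Sig$ set has the Baire property. If $X\subseteq\R^2$ is $\Del$,
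then so is $\{(y,t):X_y\text{ is comeager in }N_t\}$.
\end{proposition}

\begin{proof}
Let $T$ be a $\Sig$ tree on $\omega\times\Lambda$. We claim that either
$p[T]$ is meager, or $p[T']$ is comeager in some $N_t$ for some countable
subtree $T'$.

Consider pairs $(t,u)\in\omega^{<\omega}\times\Lambda^{<\omega}$. Call
such a pair \emph{legal} if $|u|\leq|t|$ and $(t\res|u|,u)\in T$. Apply
Lemma~\ref{lem:tools}(c) to the following property of $(t,u)$ and $Z$:
there is $t'\supseteq t$ such that $Z$ contains no legal pair
$(t'',u\cat\xi)$ with $t''\supseteq t'$.

In case (i), for every $(t,u)\in K$ the sequences $t''$ for which $K$
contains a legal pair $(t'',u\cat\xi)$ are dense above $t$. Start from
one pair $(t,u)\in K$ and close under witnesses for this. The countably
many legal pairs obtained generate a countable subtree $T'$ of $T$. Every
$x\in N_t$ which is generic for the corresponding dense sets lies in
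$p[T']$.

In case (ii), selection gives a $\Del$ function
$(t,u)\mapsto h_u(t)\supseteq t$ such that
$\rho(t'',u\cat\xi)<\rho(t,u)$ for all legal pairs $(t'',u\cat\xi)$ with
$t''\supseteq h_u(t)$. The functions $h_u$ form an enumerable set, so
there are only countably many of them. Hence comeager many $x$ have the
property that, for every $u$, $h_u(x\res n)\subseteq x$ for infinitely
many $n$. Suppose that $(x,f)\in[T]$ for such an $x$. Choose numbers
$n_i\geq i$ with $h_{f\res i}(x\res n_i)\subseteq x\res n_{i+1}$. Then
the values $\rho(x\res n_i,f\res i)$ decrease strictly, which is
impossible. So $p[T]$ is meager, and the claim is proved.

Given a $\Sig$ set, remove from it all $N_t$ in which it is comeager. The
rest is $\Sig$ and is comeager in no $N_t$, so it is meager by the claim.
This proves the Baire property.

If $X=p[T]\subseteq\R^2$, then by the claim $X_y$ is nonmeager in $N_t$
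iff $p[T']_y$ is nonmeager in $N_t$ for some countable subtree $T'$ of
$T$. This is a $\Sig$ condition. Now $X_y$ is comeager in $N_t$ iff it is
nonmeager in $N_{t'}$ for all $t'\supseteq t$, and also iff its
complement is meager in $N_t$. For $X\in\Del$ the first description is
$\Sig$ and the second is $\Pil$.
\end{proof}

The next proof is the basis argument of Kechris \cite{Kechris73}.

\begin{lemma}\label{lem:outside}
There is a $\Del$ function $f\colon\R\to\R$ with $f(y)\notin L[y]$ for
all $y$.
\end{lemma}

\begin{proof}
The reals of $L[y]$ form an enumerable set, so they are countable. Thus
the $\Pi^1_2$ set $B:=\{(y,z):z\notin L[y]\}$ has comeager sections. Let
$(\varphi_n)$ be a scale on $B$ consisting of $\Del$-norms. Say that $t$
\emph{settles} $n$ for $y$ if $\varphi_n(y,\cdot)$ is constant on a
comeager subset of $N_t$. By the Kuratowski--Ulam theorem this means that
$\varphi_n(y,z)=\varphi_n(y,z')$ for comeager many $(z,z')\in N_t^2$, so
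it is a $\Del$ condition. By Fact~\ref{fact:category}(b) and
Proposition~\ref{prop:baire}, the sequences which settle $n$ are dense.

Let $t_0:=\varnothing$, and let $t_{n+1}$ be the first proper extension
of $t_n$ which settles $n$, in a fixed enumeration of
$\omega^{<\omega}$. Put $f(y):=\bigcup_nt_n$. Choose
$z_n\in N_{t_{n+1}}\cap B_y$ at which $\varphi_0,\dots,\varphi_n$ take
their generic values. Then $z_n$ converges to $f(y)$ and all norms are
eventually constant, so $(y,f(y))\in B$.
\end{proof}

\subsection{Models closed under terms}

Let $\PP$ be a countable partial order. A property holds for \emph{almost
every} filter $G$ on $\PP$ if it holds for all filters which meet every
member of some fixed countable family of dense sets. This is a category
quantifier. Given $p\in\PP$ and an enumeration of $\PP$, a real $x$
determines a descending sequence starting at $p$: at step $i$, move to
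the $x(i)$-th condition if it extends the current one. A property holds
for almost every $G\ni p$ iff, for comeager many $x$, it holds for the
filter generated by this sequence. So Proposition~\ref{prop:baire}
applies to this quantifier, uniformly in a code for $\PP$.

\begin{lemma}\label{lem:model}
Let $f\colon\R\to\R$ be $\Del$ and $a\in\R$. There is a transitive model
$N\subseteq\HC$ of $\ZFC$ of height $\omega_1$, with $a\in N$, which has
the following property. For every $\PP\in N$ and every $\PP$-name
$\tau\in N$ for a real, there is a name $\sigma\in N$ such that
$\sigma^G=f(\tau^G)$ for almost every $G$.
\end{lemma}

\begin{proof}
Let $F$ be the set of all $(\PP,\tau,p,n,i)\in\HC$ such that, for almost
every $G\ni p$, $\tau^G$ is a real and $f(\tau^G)(n)=i$. Then $F$ is
$\Del$ in the codes. Put $N:=L_{\omega_1}[F,a]$. The relation ``$v$ codes
$L_{|w|}[F,a]$ with its canonical well-order'' is $\Sig$. So for every
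$\beta<\omega_1$, using a code for $\beta$ as a parameter, the subsets of
$\beta$ in $N$ form an enumerable set. By \eqref{eq:standing} there are
only countably many of them.

Let $A:=F\cap N$ and $M:=L[A,a]$, and let $z\in M$ be a subset of some
$\beta<\omega_1$. Take a countable elementary submodel of a large
$H(\theta)$ which contains $z$, $\beta$, $A$ and $a$, and let $\alpha$ be
its intersection with $\omega_1$. The transitive collapse fixes $z$ and
maps $A$ to $\bar A:=A\cap L_\alpha[A,a]\in N$. So
$z\in L_\gamma[\bar A,a]$ for a countable $\gamma$, and hence $z\in N$.
It follows that $\omega_1$ is inaccessible in $M$ and that
$N=V_{\omega_1}\cap M$. Thus $N\models\ZFC$.

Given $\PP$ and $\tau$, let $\sigma\in N$ be the name which puts $(n,i)$
into $\sigma^G$ iff $(\PP,\tau,p,n,i)\in F$ for some $p\in G$. Almost
every $G$ is $N$-generic, so that $\tau^G$ is a real. By the Baire
property, for each $n$ the conditions $p$ with $(\PP,\tau,p,n,i)\in F$
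for some $i$ are dense. Hence $\sigma^G=f(\tau^G)$ for almost every $G$.
\end{proof}

By pairing, Lemma~\ref{lem:model} applies to finitely many functions at
once.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:countable}, \eqref{eq:standing} holds at level $k$. So
Propositions~\ref{prop:psp} and~\ref{prop:baire} apply.

Let $a$ be a real. Take $f$ from Lemma~\ref{lem:outside} and $N$ from
Lemma~\ref{lem:model}. Suppose that $N$ satisfies ``$a^\#$ does not
exist''. By Fact~\ref{fact:woodin} there are $\PP,\tau\in N$ such that
$\PP$ forces over $N$ that $\tau$ is a real and $\R\subseteq L[\tau]$.
For almost every $G$ we then have
$f(\tau^G)\in\R\cap N[G]\subseteq L[\tau^G]$, contrary to the choice of
$f$. So $N$ satisfies ``$a^\#$ exists''. Being $a^\#$ is a $\Pi^1_2(a)$
property and $\omega_1\subseteq N$, so $a^\#$ exists by Shoenfield
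absoluteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:countable}, \eqref{eq:standing} holds at arbitrarily
high levels. So (1) and (2) follow from Propositions~\ref{prop:psp}
and~\ref{prop:baire}, and Lemma~\ref{lem:model} applies to all projective
functions.

Let $X$ be projective. Consider tuples $(\PP,\tau,D,\mathcal D)\in\HC$,
where $\tau$ is a $\PP$-name, $D\subseteq\PP$, and $\mathcal D$ is a
family of dense subsets of $\PP$. Call a filter $G$ \emph{exceptional} if
the equivalence
\begin{equation}\label{eq:capture}
\tau^G\in X\iff G\cap D\neq\varnothing
\end{equation}
fails. By Fact~\ref{fact:basic}(a) there is a projective function $h$
with the following property. If $w$ codes such a tuple and some
exceptional filter meets all sets in $\mathcal D$, then $h(w)$ codes such
a filter, relative to the enumeration of $\PP$ given by $w$. Let $N$ be
given by Lemma~\ref{lem:model} for $h$ and the characteristic function of
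$X$.

Fix $\PP\in N$ and a name $\tau\in N$ for a real. The name for the value
of the characteristic function gives a set $D\in N$ such that almost
every $G$ satisfies \eqref{eq:capture}. We claim that \emph{every}
$N$-generic $G$ satisfies it.

Suppose not, and let $\mathcal D$ be the family of all dense subsets of
$\PP$ in $N$. Let $\QQ\in N$ be a collapse which adds a code for
$(\PP,\tau,D,\mathcal D)$. The name for the value of $h$ at this code
gives a $\QQ$-name $\dot G\in N$ such that $\dot G^H$ is exceptional and
$N$-generic for almost every filter $H$ on $\QQ$. Let $E\subseteq\PP$ be
any dense set, not necessarily in $N$, and let $q\in\QQ$. The set
$I:=\{p:q\Vdash\check p\notin\dot G\}$ belongs to $N$. It is not dense,
because $\dot G^H$ is $N$-generic for some $N$-generic $H\ni q$. So some
condition has no extension in $I$, and hence there is $p\in E\setminus I$.
Some extension of $q$ then forces $\check p\in\dot G$. As $q$ was
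arbitrary, $\dot G^H$ meets $E$ for almost every $H$. Apply this to
countably many dense sets which guarantee \eqref{eq:capture}. Then
$\dot G^H$ is not exceptional for almost every $H$, a contradiction. This
proves the claim.

For (3), let $\PP$ be the random forcing of $N$ and $\tau$ the name for
the random real. By the claim, $X$ agrees with a Borel set on the reals
which are random over $N$. These have full measure, since $N$ has only
countably many reals.

For (4), regard $X$ as a subset of $[\omega]^\omega$. Let $\PP$ be the
Mathias forcing of $N$ and $\tau$ the name for the Mathias real. By
\cite{Mathias}, some condition $(\varnothing,A)$ decides whether the
generic filter meets $D$, and every infinite subset of a Mathias real
over $N$ is again a Mathias real over $N$. Let $b\subseteq A$ be a
Mathias real over $N$. By the claim, $[b]^\omega$ is contained in $X$ or
disjoint from $X$.
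\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first assertion follows from Theorem~\ref{thm:main} and
Fact~\ref{fact:basic}(a). By Theorem~\ref{thm:local} every real has a
sharp. Let $a$ be the parameter of a $\Pil^1_3$-norm on a universal
$\Pi^1_3$ set. For all $x\geq_Ta$, the class $\Pi^1_3(x)$ has the
reduction property, so $\Sigma^1_3(x)$ has the separation property. Now
apply Fact~\ref{fact:steel}.
\end{proof}

\section{Questions}\label{sec:questions}

By Theorem~\ref{thm:main}, the scale version of the twelfth Delfino
problem takes the following form.

\begin{question}
If $\Scale(\Pil^1_{2n+1})$ holds for all $n$, does $\PD$ hold?
\end{question}

The second level in Theorem~\ref{thm:local} is used only in
Lemma~\ref{lem:countable}. There, passing from an $\omega_1$-sequence of
distinct reals to a sequence of codes raises the complexity. So a
negative answer to the next question would require a model with a
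$\Del^1_k$ sequence of $\omega_1$ distinct reals, but with no $\Del^1_k$
choice of codes for the countable ordinals.

\begin{question}
Does $\Scale(\Pil^1_k)$ for a single $k\geq3$ imply that every real has a
sharp?
\end{question}

\end{document}
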